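\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dt}{\Delta t}
\newcommand{\del}{\partial}
\newcommand{\Levy}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dif}{\,\mathrm{d}}

\begin{document}

\title[Optimal error estimates for convection-diffusion equations]{Optimal
error estimates for monotone methods for degenerate fractional and local
convection-diffusion equations}
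\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Degenerate convection-diffusion equations, fractional Laplacian,
L\'evy operators, entropy solutions, monotone methods, optimal convergence rate}

\begin{abstract}
We prove that monotone difference methods for strongly degenerate
convection-diffusion equations converge in $L^1$ at the optimal rate
$\Delta x^{1/2}$. The result holds in every dimension $d$, for $BV$ data and
Lipschitz nonlinearities, for explicit and implicit time stepping, and for
fractional Laplacians of every order $\lambda\in(0,2]$, the classical Laplacian
included. It also holds for non-symmetric stable-like operators. The exponents
known before were $(2-\lambda)/2$ for $1<\lambda<2$, and $1/3$ (if $d=1$) or
$2/(19+d)$ for $\lambda=2$. For L\'evy measures of order $\lambda\in(1,2)$ that
are only bounded from above we also improve the known exponent, and we show that
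for $d\ge2$ no monotone discretization reaches $1/2$ uniformly in that class.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the rate at which monotone difference methods converge to
the entropy solution of
\begin{equation}\label{eq}
\begin{cases}
\del_tu+\Div f(u)=\Levy A(u),& x\in\R^d,\ t>0,\\
u(x,0)=u_0(x),&x\in\R^d.
\end{cases}
\end{equation}
Here $\Levy$ is either the Laplacian or a L\'evy operator
\[
\Levy^\mu\phi(x)=\int_{|z|>0}\big(\phi(x+z)-\phi(x)-z\cdot\nabla\phi(x)\mathbf 1_{|z|<1}\big)\dif\mu(z).
\]
We always assume that
\begin{itemize}
\item[(A.1)] $f:\R\to\R^d$ is Lipschitz and $f(0)=0$,
\item[(A.2)] $A:\R\to\R$ is Lipschitz and non-decreasing, and $A(0)=0$,
\item[(A.3)] $u_0\in L^1(\R^d)\cap L^\infty(\R^d)\cap BV(\R^d)$.
\end{itemize}
Thus $A$ may be constant on intervals, and solutions may have shocks. We consider
three classes of operators.
\begin{itemize}
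\item[(L.1)] $\Levy=-(-\Delta)^{\lambda/2}$ with $\lambda\in(0,2]$.
\item[(L.2)] $\Levy=\Levy^\mu$ and $\lambda\in(1,2)$. In polar coordinates on
$\{|z|<1\}$,
\[
\dif\mu=g(r\vartheta)\,r^{-1-\lambda}\dif r\dif\Sigma(\vartheta),
\]
where $g$ is measurable and lies between two positive constants, and $\Sigma$ is
a finite measure on the sphere that is not carried by a hyperplane through $0$.
Moreover $\int_{|z|\ge1}|z|^{\bar p}\dif\mu<\infty$ for some $\bar p>1$.
\item[(L.3)] $\Levy=\Levy^\mu$, $\lambda\in(1,2)$, and
$\mu(|z|>r)\le c_\lambda r^{-\lambda}$ for $0<r\le1$.
\end{itemize}
No symmetry or smoothness is required in (L.2). This class contains the
nondegenerate stable operators and the CGMY operators of order
$\lambda\in(1,2)$. The class (L.3) contains all \emph{fractional measures} of
such an order, that is, all L\'evy measures with
$\dif\mu\le c|z|^{-d-\lambda}\dif z$ on the unit ball.

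Let $h=\Delta x$. For conservation laws the error of a monotone method is
$O(h^{1/2})$ by Kuznetsov \cite{Kuz}, and this is sharp \cite{TT}. Cifani and
Jakobsen \cite{CJ14} extended Kuznetsov's theory to \eqref{eq}. For fractional
measures and an implicit method they obtained
\[
h^{1/2}\ \ (\lambda<1),\qquad h^{1/2}|\ln h|\ \ (\lambda=1),\qquad
h^{(2-\lambda)/2}\ \ (1<\lambda<2).
\]
For their explicit method the exponent is $\frac{2-\lambda}{2+\lambda}$ when
$\lambda>\frac23$, $\lambda\neq1$. Both exponents vanish as $\lambda\to2$. For
$\Levy=\Delta$, the exponent $1/11$ of \cite{KKR} in one dimension was improved
to $1/3$ by Karlsen, Risebro and Storr{\o}sten \cite{KRS14}. In $d$ dimensions
the same authors obtained $2/(19+d)$ in $L^1_{\rm loc}$, and left the optimal
exponent as an open problem \cite{KRS16}. To our knowledge these are the best
results available for general $f$ and $A$.

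Our main contribution is the optimal estimate. Under (L.1) or (L.2), and with
$\dt\le ch^{1\vee\lambda}$, we prove in Theorem \ref{th:main} that
\[
\max_{t_n\le T}\|u(t_n)-U^n\|_{L^1(\R^d)}\le C_T\,h^{1/2}
\]
for both the explicit and the implicit method. Any monotone Lipschitz flux can be
used. Under (L.1) the diffusion can be discretized by $-(-\Delta_h)^{\lambda/2}$,
where $\Delta_h$ is the $(2d+1)$-point Laplacian. For $\lambda=2$ this is the
standard method studied in \cite{KRS14,KRS16}. Under (L.2) one can use a
quadrature rule with corrected moments.

Our second contribution concerns (L.3), where the diffusion may be very weak in
some directions. We give a method with exponent $\frac2{2+\lambda+\lambda^2}$,
which exceeds $\frac{2-\lambda}2$ for every $\lambda\in(1,2)$. The exponent is
$\frac1{1+\lambda}$ if $\Levy A(u_0)$ is a finite measure (Theorem
\ref{th:deg}). For $d\ge2$ we prove that $\frac1{1+\lambda}$ is optimal in this
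class, and that no monotone discretization has a uniform exponent above
$\frac{d+1}{2(d+\lambda)}<\frac12$ for fractional measures (Theorem
\ref{th:lower}). So the lower bound on $\mu$ in (L.2) cannot simply be dropped.

The difficulty identified in \cite{KRS14,KRS16} is that there is no discrete
chain rule with which to match the exact and the numerical entropy dissipation.
We avoid this comparison. Instead we compare the grids $2h\Z^d$ and $h\Z^d$, and
sum over dyadic refinements. Two discretizations $L_0,L_1$ on the \emph{same}
grid differ essentially by $NL_0$, where $N$ is a convolution with mean zero at
scale $h$. By the equation, $NL_0A(u)$ is then a first order difference of
$\del_tu+\Div f(u)$, and an artificial viscosity of size $h$ controls it. To
change the grid we construct one fine and one coarse operator which come from
the same network by eliminating different nodes. On this network Kato's
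inequality is exact.

Several tools are taken from elsewhere. The comparison on one grid uses the
nonlinear adjoint method of Evans \cite{Ev}, which was applied to schemes for
Hamilton--Jacobi equations in \cite{CGT}. We write entropy errors in divergence
form as Bouchut and Perthame do \cite{BP}. Time regularity by rescaling is due to
Alibaud, Cifani and Jakobsen \cite{ACJ14}, building on \cite{CG}. Couplings of
L\'evy measures were used for viscosity solutions in \cite{GMS}. For powers of
$\Delta_h$ see \cite{CRSTV,DEJ}, for moment corrections see \cite{AR}, and for
their error analysis for Bellman equations see \cite{ChJ}. Our lower bound
combines the grid obstruction of Motzkin and Wasow \cite{MW} with a nonlinear
example.

Section \ref{sec:prelim} contains the entropy formulation and a Kuznetsov type
lemma. The methods are defined in Section \ref{sec:method}, and the discrete
operators are studied in Section \ref{sec:prop}. After a time regularity estimate
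in Section \ref{sec:time}, we derive the main theorem in Section
\ref{sec:error} from two comparison results. The class (L.3) is treated in
Section \ref{sec:deg}, and the comparison results are proved in Section
\ref{sec:pf}.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the $L^1$ norm of a function and for the total variation
of a measure. A finite measure $\nu$ is identified with the operator
$\nu\phi(x)=\int\phi(x+z)\dif\nu(z)$, whose symbol is
$\hat\nu(\xi)=\int e^{i\xi\cdot z}\dif\nu(z)$. Products of measures are
convolutions, and $1=\delta_0$. A \emph{jump operator} is an operator
$L=\nu-\|\nu\|$ with $\nu\ge0$ finite. The symbol of $\Levy$ is denoted by
$-\psi$, and $\rho_\epsilon$ is a standard even mollifier.

We fix $T>0$ and let $0<h\le1\le\Lambda$. The constants $c,C>0$ may depend on $d$,
$T$, the constants in the hypotheses, the Lipschitz constants of the
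nonlinearities, and a bound for $\|u_0\|+|u_0|_{BV}$. They never depend on $h$,
$\dt$ or $\Lambda$.

Let $q(u,k)=\sgn(u-k)(f(u)-f(k))$, with $\sgn0=0$. We allow a drift
$b\cdot\nabla$ to be added to $\Levy^\mu$, since it can be moved into $f$. In
particular $\Levy$ may be a jump operator.

\begin{definition}[Entropy solutions]
A bounded function $u\in C([0,\infty);L^1)$ with $u(0)=u_0$ is an entropy
solution of \eqref{eq} if, in the sense of distributions,
\begin{equation}\label{ent}
\del_t|u-k|+\Div q(u,k)\le\sgn(u-k)LA(u)+(\Levy-L)|A(u)-A(k)|
\end{equation}
for all $k\in\R$ and all jump operators $L=\nu-\|\nu\|$ with $\nu\le\mu$. If
$\Levy=\Delta$, we take $L=0$ and also require
$\nabla A(u)\in L^2(\R^d\times(0,T))$ for all $T$.
\end{definition}

By Kato's inequality $\sgn(u-k)LA(u)\le L|A(u)-A(k)|$, it is enough to check
\eqref{ent} for $\nu=\mathbf 1_{|z|>r}\mu$ along a sequence $r\to0$. So this is
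the usual definition.

\begin{theorem}[Well-posedness, \cite{CJ11,ACJ12,Car,KR}]
There is a unique entropy solution $u(t)=S^\Levy_tu_0$. It is a weak solution.
The maps $S^\Levy_t$ form a semigroup of $L^1$-contractions, satisfy the maximum
principle, and do not increase $\|\cdot\|$ or $|\cdot|_{BV}$.
\end{theorem}

Let $L$ be a jump operator and $\|LA(u_0)\|\le\Lambda$. The equation gives
$\limsup_{t\to0}\|S_t^Lu_0-u_0\|/t\le C\Lambda$. By contraction, and by the
equation once more,
\begin{equation}\label{lip}
\|S^L_tu_0-S^L_su_0\|\le C\Lambda|t-s|,\qquad\|LA(S_t^Lu_0)\|\le C\Lambda .
\end{equation}

We write $X\preceq Y$ if $X\le Y+\del_tE_0+\Div E_1$ as distributions for $t>0$,
where the functions $E_i(x,t,k)$ satisfy
\[
\big\|\sup_k|E_0(\cdot,t,k)|\big\|\le Ch,\qquad
\big\|\sup_k|E_1(\cdot,t,k)|\big\|\le Ch\Lambda .
\]
A typical error term is the following. If $\nu\ge0$ has first moment zero, then
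\begin{equation}\label{visc}
(\nu-\|\nu\|)|u-k|=\Div E,\qquad\big\|\sup_k|E|\big\|\le|u|_{BV}\int|z|^2\dif\nu,
\end{equation}
with $E=\iint_0^1z\,(|u(x+sz)-k|-|u(x)-k|)\dif s\dif\nu(z)$.

The next lemma differs from Kuznetsov's in that the constant $k$ is replaced by a
perturbation of the other solution.

\begin{lemma}[Kuznetsov type lemma]\label{lem:K}
Let $u(0)=v(0)$. Assume that $\|u(t)\|+|u(t)|_{BV}\le C$ and
$\|u(t)-u(s)\|\le C(\Lambda|t-s|+h)$, and that the same bounds hold for $v$. Let
$\Omega$ be a finite set and assume that, for all $k\in\R$ and $\omega\in\Omega$,
\begin{align*}
\del_t|u-k|+\Div q(u,k)&\preceq R_\omega(x,t,k),\\
\del_t|v-k|+\Div q(v,k)&\le R(x,t,k).
\end{align*}
Assume that there are functions $\tilde u$ and $\tilde v_\omega$ with
$\|\tilde u(t)-u(t)\|+\|\tilde v_\omega(t)-v(t)\|\le Ch$ such that, for all
$b\in\R^d$ and $t,s>0$,
\begin{equation}\label{kato}
\int\Big[\frac1{|\Omega|}\sum_\omega R_\omega\big(y+b,t,\tilde v_\omega(y,s)\big)
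+R\big(y,s,\tilde u(y+b,t)\big)\Big]\dif y\le0 .
\end{equation}
Then $\|u(\bar t)-v(\bar t)\|\le C\sqrt{h\Lambda\bar t}$ for
$h/\Lambda\le\bar t\le T$.
\end{lemma}

\begin{proof}
Let $\epsilon=\Lambda\delta=\sqrt{h\Lambda\bar t}$, so that $h\le\epsilon$ and
$\delta\le\bar t$. Let $\chi$ be the trapezoid which equals $1$ on
$[3\delta,\bar t+3\delta]$ and vanishes outside $[2\delta,\bar t+4\delta]$. Put
$\phi=\chi(t)\rho_\delta(t-s)\rho_\epsilon(x-y)$. Test the inequalities for
$u(x,t)$ with $\phi$ and $k=\tilde v_\omega(y,s)$, and the inequality for $v(y,s)$
with $\phi$ and $k=\tilde u(x,t)$. Integrate in the remaining variables, average
over $\omega$, and add.

The $R$-terms are non-positive by \eqref{kato}. The $E$-terms, and the cost of
replacing $\tilde u,\tilde v_\omega$ by $u,v$ on the left, are bounded by
$C\bar t(h/\delta+h\Lambda/\epsilon)\le C\epsilon$. After this replacement the
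flux terms cancel, and we are left with
\[
-\int|u(x,t)-v(y,s)|\,\chi'(t)\rho_\delta(t-s)\rho_\epsilon(x-y)\dif x\dif t\dif y\dif s\le C\epsilon .
\]
The left side differs from $\|u(\bar t)-v(\bar t)\|$ by at most
$C(\epsilon+\Lambda\delta+h)$.
\end{proof}

We speak of the \emph{standard case} when $R_\omega=\sgn(u-k)LA(u)$ and
$v=S^Lu_0$ for one jump operator $L$. Then \eqref{kato} holds with $\tilde u=u$
and $\tilde v_\omega=v$, because $\int\sgn(u-v)L(A(u)-A(v))\le0$.

\begin{lemma}[Coupling]\label{lem:W}
For $i=1,2$ let $u_i$ be the entropy solution with flux $f_i$, nonlocal operator
$\Levy_i$ and initial value $u_0$. Let $\Pi$ be a L\'evy measure on $\R^{2d}$
whose marginals agree, away from $0$, with the L\'evy measures of the $\Levy_i$.
Assume that
$\Levy_1-\Levy_2=\int(\delta_{z_1}-\delta_{z_2}-(z_1-z_2)\cdot\nabla)\dif\Pi$.
Then for all $\epsilon>0$,
\[
\|u_1(t)-u_2(t)\|\le C\Big(\epsilon+t\,{\rm Lip}(f_1-f_2)
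+t\int|z_1-z_2|\wedge\frac{|z_1-z_2|^2}\epsilon\dif\Pi\Big).
\]
\end{lemma}

\begin{proof}
Let $\Pi_r$ be the restriction of $\Pi$ to $|(z_1,z_2)|>r$. Use \eqref{ent} for
$u_i$, with $\nu$ the $i$th marginal of $\Pi_r$. Double the variables as above
and let $\delta\to0$. As usual, the fluxes contribute
$Ct\,{\rm Lip}(f_1-f_2)$, see \cite{ACJ12}.

Put $F(x,y)=|A(u_1(x))-A(u_2(y))|$. The sum of the two $L$-terms is at most
$\int(F(x+z_1,y+z_2)-F(x,y))\dif\Pi_r$. Let $\Phi$ be the convolution of
$\rho_\epsilon$ with the Lipschitz function $b\mapsto\int F(y+b,y)\dif y$. Then
$|\nabla\Phi|\le C$ and $|\nabla^2\Phi|\le C/\epsilon$. The terms
$\Levy_i-L$ are drifts up to $o(1)$ as $r\to0$, and the drifts differ by
$-\int(z_1-z_2)\dif\Pi_r$. So at each time the diffusion terms add up to at most
\[
\int\big(\Phi(z_1-z_2)-\Phi(0)-(z_1-z_2)\cdot\nabla\Phi(0)\big)\dif\Pi_r+o(1).
\]
Taylor's formula completes the proof.
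\end{proof}

\begin{lemma}[Limits]\label{lem:lim}
Let $L_j$ be jump operators whose symbols converge pointwise to $-\psi$. If
$\sup_j\|L_jA(u_0)\|<\infty$ and $u_j=S^{L_j}u_0\to u$ in $C([0,T];L^1)$, then
$u=S^\Levy u_0$.
\end{lemma}

\begin{proof}
By \cite[Theorem 8.7]{Sato}, $L_j\phi\to\Levy\phi$ uniformly for test functions
$\phi$. Moreover the jump measures converge weakly to $\mu$ on $\{|z|>r\}$
whenever $\mu(|z|=r)=0$, where $\mu=0$ if $\Levy=\Delta$. So the long jumps
applied to $A(u_j)$ converge in $L^1$, and we can pass to the limit in
\eqref{ent} for every $k$ such that $\{u=k\}$ is a null set. For the remaining
$k$ we average the limits from above and below. If $\Levy=\Delta$, then
\eqref{lip} shows that
$\|\nabla A(u)\|_{L^2}^2\le\|A(u)\|_{L^\infty}\|\Delta A(u)\|$ is bounded in time.
\end{proof}

\section{The numerical method}\label{sec:method}

Let $L_h$ be a jump operator carried by $h\Z^d$. Let $F_l(a,b)$, $l=1,\dots,d$, be
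numerical fluxes with Lipschitz constant $L_F$, non-decreasing in $a$,
non-increasing in $b$, and with $F_l(a,a)=f_l(a)$. We put
$D_l^-=(1-\delta_{-he_l})/h$ and
\[
\G_hU=-\sum_{l=1}^dD_l^-F_l\big(U,U(\cdot+he_l)\big)+L_hA(U).
\]
With $t_n=n\dt\le T$, the explicit and the implicit method are
\begin{align}
U^{n+1}&=U^n+\dt\,\G_hU^n,\label{expl}\\
U^{n+1}&=U^n+\dt\,\G_hU^{n+1}.\label{impl}
\end{align}
We let $U^0$ be the piecewise constant function of cell averages of $u_0$, so
that $\|U^0-u_0\|\le Ch$. For \eqref{expl} we always assume the CFL condition
\begin{equation}\label{cfl}
\dt\big(2dL_F/h+{\rm Lip}(A)\|L_h\|\big)\le1 .
\end{equation}
The methods preserve piecewise constant functions, but they make sense on all of
$L^1(\R^d)$, and we will use them there.

\begin{lemma}\label{lem:scheme}
Let $\mathcal S$ denote one step of \eqref{expl} or \eqref{impl}. Then
$\mathcal S$ is an $L^1$-contraction, and for any $L_h$,
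\begin{equation}\label{semi}
\|e^{t\G_h}u_0-S^{L_h}_tu_0\|\le C\sqrt{ht}.
\end{equation}
If $\|L_hA(u_0)\|\le\Lambda$, then $\|\mathcal Su_0-u_0\|\le C\Lambda\dt$ and
\begin{equation}\label{full}
\|\mathcal S^nu_0-S_{t_n}^{L_h}u_0\|\le C\big(\sqrt{ht_n}+\Lambda\sqrt{t_n\dt}\big).
\end{equation}
\end{lemma}

\begin{proof}
Under \eqref{cfl} the map $1+\dt\,\G_h$ is monotone and conservative, hence an
$L^1$-contraction. So $\G_h$ is Lipschitz and dissipative. Its resolvents and its
semigroup are monotone contractions which commute with translations, and
therefore they do not increase $|\cdot|_{BV}$.

The function $U=e^{t\G_h}u_0$ satisfies the usual cell entropy inequality with
source $\sgn(U-k)L_hA(U)$. The numerical entropy flux differs from $q(U,k)$ by at
most $C\sum_l|U(\cdot+he_l)-U|$. So we are in the standard case of Lemma
\ref{lem:K}, with $E_0=0$ and $\|\sup_k|E_1|\|\le Ch$. In its proof we may then let
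$\delta\to0$ and take $\epsilon=\sqrt{ht}$, which gives \eqref{semi}.

Finally $\|\G_hu_0\|\le C\Lambda$, and
$\|\mathcal S^nu_0-e^{t_n\G_h}u_0\|\le2\sqrt n\,\dt\,\|\G_hu_0\|$. This is the
nonlinear Chernoff estimate \cite{MO} for \eqref{expl} and the Crandall--Liggett
estimate \cite{CL} for \eqref{impl}.
\end{proof}

We measure the truncation error of $L_h$ one scale at a time. For $r>0$ let
$K_r=\{\xi:1\le r|\xi|_\infty\le4\}$, $w_r=1+r^{-\lambda}$, and
\[
[m]_r=\inf\Big\{\int(1+|z|/r)\dif|\nu|(z):\ \hat\nu=m\text{ on }K_r\Big\}.
\]
This seminorm is submultiplicative and bounds $|m|$ on $K_r$. It is in turn
controlled by finitely many rescaled derivatives of $m$ near $K_r$. If $T_j$ is
the Taylor polynomial of $e^{i\xi\cdot z}$ of degree $j\le2$, then
\begin{equation}\label{taylor}
[e^{i\xi\cdot z}-T_j]_r\le C(|z|/r)^{j+1}.
\end{equation}
For $|z|\le r$ this follows from the integral form of the remainder, and for
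$|z|>r$ from the triangle inequality. Under (L.1) or (L.2) we therefore have
\begin{equation}\label{symb}
[\psi]_r\le Cw_r\quad(r>0),\qquad1+\re\psi(\xi)\ge c|\xi|^\lambda .
\end{equation}
For the lower bound under (L.2) we use that
$\int_{|z|\le r}(z\cdot e)^2\dif\mu\ge cr^{2-\lambda}$ for $|e|=1$ and $r\le1$.

\begin{definition}\label{def:adm}
A jump operator $L_h$ on $h\Z^d$ with symbol $-\psi_h$ is \emph{admissible} if,
with $\gamma>1$ and $c,C$ independent of $h$, we have
$\|L_h\|\le Ch^{-\lambda}$ and
\begin{align*}
1+\re\psi_h(\xi)&\ge c|\xi|^\lambda&&\text{for }|\xi|_\infty\le\pi/h,\\
[\psi_h-\psi]_r&\le C(h/r)^\gamma w_r&&\text{for }r\ge h .
\end{align*}
\end{definition}

For such operators \eqref{cfl} holds when $\dt\le ch^{1\vee\lambda}$.

\begin{lemma}[Admissible operators]\label{lem:ex}
{\rm(a)} Assume {\rm(L.1)}. Let $\Theta$ be a symmetric probability measure on
$h\Z^d$ with $\hat\Theta(\xi)=g(h\xi)$. Here $g$ is smooth and independent of $h$,
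$g<1$ outside $2\pi\Z^d$, and $g(\xi)=1-a|\xi|^2+O(|\xi|^4)$ with $a>0$. Then
\[
L_h=-M(1-\Theta)^{\lambda/2}=M\Big(\sum_{j\ge1}c_j\Theta^j-1\Big),\qquad M=(ah^2)^{-\lambda/2},
\]
is admissible.

{\rm(b)} Assume {\rm(L.2)}, and fix $\beta>0$ with $1+3\beta<\lambda\wedge\bar p$.
For $z\in\R^d$ let $Q_z$ be a probability measure on $h\Z^d$ with mean $z$ and
covariance $\sigma_z^2\,{\rm Id}$, where $\sigma_z$ depends only on $|z|$. Assume
that
\[
\sigma_z\le Ch(1+|z|/h)^\beta,\qquad\int|y-z|^3\dif Q_z(y)\le C\sigma_z^3,
\]
and that $|\hat Q_z(\xi)|\le1-c|h\xi|^2$ for $|\xi|_\infty\le\pi/h$. If $R$ is a
large constant and $\ell=Rh<1$, there is a measure $\nu\ge0$ with at most $2d+1$
atoms in $\{|z|\le\ell\}$ such that
\[
L_h=\int(Q_z-1)\dif\tilde\mu(z),\qquad\tilde\mu=\mathbf 1_{|z|>\ell}\,\mu+\nu,
\]
is admissible.
\end{lemma}

In (a), the simple random walk gives $L_h=-(-\Delta_h)^{\lambda/2}$. In (b) one
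may take the weights of the tensor product quadratic B-spline, for which
$\sigma_z=h/2$.

\begin{proof}
(a) The binomial coefficients $c_j$ are non-negative and sum to $1$, so $L_h$ is a
jump operator. We have
\[
\psi_h-\psi=|\xi|^\lambda\Big(\Big(\frac{1-g(h\xi)}{a|h\xi|^2}\Big)^{\lambda/2}-1\Big).
\]
Near $K_r$, $r\ge h$, its derivatives of order $j$ are
$O((h/r)^2r^{j-\lambda})$. So $\gamma=2$ will do, and the other two conditions
are clear.

(b) Let $b=-\int_{\ell<|z|<1}z\dif\mu$ and
$\mathsf C=\int_{|z|\le\ell}z\otimes z\dif\mu$. Then $|b|\le C\ell^{1-\lambda}$,
and the eigenvalues of $\mathsf C$ are comparable to $\ell^{2-\lambda}$. We choose
$\nu$ so that
\begin{equation}\label{mom}
\int z\dif\nu=b,\qquad\int z\otimes z\dif\nu+{\rm Id}\int\sigma_z^2\dif\tilde\mu=\mathsf C .
\end{equation}
One atom at $\kappa\ell b/|b|$ gives the first identity. Its second moment is
$\kappa\ell|b|$, which is small compared with $\ell^{2-\lambda}$ if $\kappa$ is a
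small constant. This atom and the long jumps contribute
$O(R^{2\beta-2}\ell^{2-\lambda})$ to $\int\sigma_z^2\dif\tilde\mu$. For large $R$,
what remains of $\mathsf C$ therefore has eigenvalues
$\mathsf c_i\asymp\ell^{2-\lambda}$, with orthonormal eigenvectors $\mathsf e_i$.
We put masses $m_i$ at $\pm\ell\mathsf e_i$, where
$2\ell^2m_i+2\sigma_{\ell\mathsf e_1}^2\sum_jm_j=\mathsf c_i$. For large $R$ this
system has a solution $m_i\asymp\ell^{-\lambda}$. In particular
$\|\tilde\mu\|\le Ch^{-\lambda}$.

By \eqref{mom},
\[
\psi-\psi_h=\int\big(\hat Q_z-e^{i\xi\cdot z}+\tfrac12\sigma_z^2|\xi|^2\big)\dif\tilde\mu
+\int_{|z|\le\ell}(e^{i\xi\cdot z}-T_2)\dif(\nu-\mu).
\]
Write the first integrand as
\[
\big(\hat Q_z-e^{i\xi\cdot z}(1-\tfrac12\sigma_z^2|\xi|^2)\big)
+\tfrac12\sigma_z^2|\xi|^2(1-e^{i\xi\cdot z}).
\]
By \eqref{taylor} and for $r\ge h$, its seminorm is at most
\[
Cr^{-3}\big(\sigma_z^3(1+|z|/r)+\sigma_z^2|z|\big)\le C(h/r)^3(1+|z|/h)^{1+3\beta}.
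\]
Integrating, and using \eqref{taylor} for the second integral, we get
$[\psi-\psi_h]_r\le Ch^{3-\lambda}r^{-3}$. Thus $\gamma=3-\lambda$ will do.
Together with \eqref{symb} this gives the lower bound for $|\xi|\le c'/h$, with
$c'$ small. For larger $\xi$ we use $\re\psi_h\ge c\|\nu\||h\xi|^2$.
\end{proof}

\section{Properties of the discrete operators}\label{sec:prop}

Throughout this section we assume (L.1) or (L.2).

\begin{lemma}\label{lem:mult}
{\rm(a)} If $[m]_r\le C$ and $|m|\ge c$ on $K_r$, then $[1/m]_r\le C'(c,C,d)$.

{\rm(b)} Let $m$ be continuous and $\frac{2\pi}h\Z^d$-periodic. Assume that
$[m]_r\le C(h/r)^\gamma$ for $r\ge h$, where $\gamma>0$. Then $m=\hat N$ for a
measure $N$ on $h\Z^d$ with $\hat N(0)=0$ and $\|N\|\le C'$. If $\gamma>1$, then
also $\int|z|\dif|N|\le C'h$.
\end{lemma}

\begin{proof}
(a) By scaling we take $r=1$. After convolution with a fixed Schwartz function,
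$m$ is represented by a function $\nu$ in a bounded subset of
$W^{1,1}\cap L^1(|z|\dif z)$. This set is precompact in $L^1$. Since $\hat\nu$ is
uniformly Lipschitz, $|\hat\nu|\ge c/2$ on a fixed compact neighbourhood $K'$ of
$K_1$. By Wiener's lemma, continuity of inversion, and compactness, $1/\hat\nu$
agrees on $K'$ with the symbol of an $L^1$ function of bounded norm. Let $\chi$ be
a cutoff supported in $K'$ and equal to $1$ on $K_1$. Then $\chi/\hat\nu$ and its
gradient $\nabla\chi/\hat\nu-\chi\nabla\hat\nu/\hat\nu^2$ are symbols of $L^1$
functions of bounded norm. This is the claim.

(b) Take a smooth dyadic family $\chi_j$, $j\ge0$, with $\chi_j$ supported in
$K_{2^jh}$, whose periodizations sum to $1$ outside $\frac{2\pi}h\Z^d$. Let
$r=2^jh$ and $\hat\nu=m$ on $K_r$. Convolve $\nu$ with the kernel of $\chi_j$ and
sample the result on $h\Z^d$. By Poisson's formula this gives a measure $N_j$
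whose symbol is the periodization of $m\chi_j$. Moreover $\hat N_j(0)=0$, and
$\int(1+|z|/r)\dif|N_j|\le C2^{-j\gamma}$ for a nearly optimal $\nu$. Take
$N=\sum_jN_j$.
\end{proof}

\begin{lemma}\label{lem:ratio}
{\rm(a)} If $L_h$ is admissible and $\phi\in L^1$, then
$\|L_h\phi\|\le C(\|\Levy\phi\|+\|\phi\|)$.

{\rm(b)} Let $L_0,L_1$ be admissible on $h\Z^d$, and let
$L_\theta=(1-\theta)L_0+\theta L_1$ for $0\le\theta\le1$. Then
$L_1-L_0=N_\theta(L_\theta-1)$, where $\hat N_\theta(0)=0$, and
$|N_\theta|\le\bar N$ for a measure with $\int(h+|z|)\dif\bar N\le Ch$.
\end{lemma}

\begin{proof}
(a) Let $\chi$ be smooth, equal to $1$ for $|h\xi|_\infty\le2$ and to $0$ for
$|h\xi|_\infty\ge3$. Then $\psi_h=\chi\psi+(1+\psi)m$ with
\[
m=\chi\frac{\psi_h-\psi}{1+\psi}+(1-\chi)\frac{\psi_h}{1+\psi}.
\]
By \eqref{symb} and Lemma \ref{lem:mult}\,(a), $[1/(1+\psi)]_r\le C/w_r$. The
dyadic pieces of the first term are thus symbols of measures of norm
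$C(h/r)^\gamma$, $r\ge h$. Those of the second term have norm
$Ch^{-\lambda}r^\lambda$, $r\le h$. Both series converge.

(b) In the same way $[1/(1+\psi_\theta)]_r\le C/w_r$ for $r\ge h$. Apply Lemma
\ref{lem:mult}\,(b) to $\hat N_\theta=(\psi_1-\psi_0)/(1+\psi_\theta)$. Since
$\del_\theta N_\theta=-N_\theta^2$, we can take
$\bar N=|N_0|+\int_0^1|N_\theta|^2\dif\theta$.
\end{proof}

We now construct the operators that link two grids. Let $P$ be the binomial
probability measure on $h\Z^d$ with
\[
\hat P(\xi)=\prod_{l=1}^d\cos^{2n}(h\xi_l/2),\qquad n\ge2 .
\]
It is symmetric and has finite support. Let $I$ be a probability measure on
$h\Z^d$ which is \emph{band-limited}: $\hat I(\xi)=0$ if $|\xi|\ge1/h$ and
$|\xi|_\infty\le\pi/h$. For $\omega\in\Omega=\{0,1\}^d$, let $I_\omega$ be $2^d$
times the restriction of $I$ to $h\omega+2h\Z^d$, and define $P_\omega$ in the
same way. Then
\begin{equation}\label{alias}
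\hat I_\omega(\xi)=\sum_{k\in\Omega}(-1)^{k\cdot\omega}\hat I(\xi+\pi k/h),
\end{equation}
and likewise for $P_\omega$. So $I_\omega$ and $P_\omega$ are probability
measures, $P_\omega$ is symmetric, and $\hat I_\omega=\hat I$ for
$|\xi|_\infty\le2/h$. For $M>0$ we define
\[
\bar L_h=M(PI-1),\qquad
L_h^\sharp=M\Big(2^{-d}\sum_\omega P_\omega I_\omega-1\Big),\qquad
N_\omega=(I-I_\omega)P .
\]
The operator $L_h^\sharp$ is carried by $2h\Z^d$. Since $(I-I_\omega)I=0$, we
have the identity
\begin{equation}\label{key}
(1+N_\omega)\bar L_h=M(I_\omega P-1).
\end{equation}

\begin{lemma}[Two-grid operators]\label{lem:two}
There is an $n$ such that, for all small $h$, one can choose $I$ and $M$ with the
following properties.
\begin{itemize}
\item[(i)] $\bar L_h$ is admissible on $h\Z^d$, and $L_h^\sharp$ is admissible on $2h\Z^d$.
\item[(ii)] $\sum_\omega\|N_\omega\|\le\frac1{32}$ and
$\int|z|^2\dif|N_\omega|\le Ch^2$. The mass and the first moment of $N_\omega$ vanish.
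\item[(iii)] $M\|(I_\omega-P_\omega)\phi\|\le C(\|L_h^\sharp\phi\|+\|\phi\|)$ for $\phi\in L^1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B\ge0$ be a radial Schwartz function with integral $1$ and with $\hat B$
supported in the unit ball. For $\varrho\ge h$ put
\[
B_{z,\varrho}=\sum_{y\in h\Z^d}(h/\varrho)^dB\big((y-z)/\varrho\big)\delta_y .
\]
Its symbol is $e^{i\xi\cdot z}\hat B(\varrho\xi)$ for $|\xi|_\infty\le\pi/h$. So it
is a band-limited probability measure with mean $z$ and covariance
$c\varrho^2{\rm Id}$.

Under (L.1) we use Lemma \ref{lem:ex}\,(a) with $\Theta=PB_{0,h}$, and set
$I=B_{0,h}\sum_jc_j\Theta^{j-1}$. Under (L.2) we use Lemma \ref{lem:ex}\,(b) with
$Q_z=PB_{z,\varrho(z)}$ and $\varrho(z)=h(1+|z|/h)^\beta$, and set
$M=\|\tilde\mu\|$ and $I=M^{-1}\int B_{z,\varrho(z)}\dif\tilde\mu$. In both cases
$M\le Ch^{-\lambda}$.

(i) The operator $\bar L_h$ is the one given by Lemma \ref{lem:ex}. The symbol
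$-\psi^\sharp$ of $L_h^\sharp$ equals that of $\bar L_h$ for $|\xi|_\infty\le2/h$,
and this set contains $K_r$ for all $r\ge2h$.

(ii) Let $P^{(k)}$ be the measure with symbol $\hat P(\xi+\pi k/h)$. By
\eqref{alias}, $|N_\omega|\le\sum_{k\ne0}|IP^{(k)}|$. For $k\neq0$ the symbol of
$P^{(k)}$ has a factor $\sin^{2n}(h\xi_l/2)$. As a function of $h\xi$ it therefore
tends to $0$ in $C^\infty(\{|h\xi|_\infty\le2\})$ as $n\to\infty$. Multiplying it
by a cutoff equal to $1$ on the support of $\hat I$, we see that
$\|IP^{(k)}\|\to0$, uniformly over all band-limited probability measures $I$. We
fix $n$ so large that the first bound holds, that $2n>d+3$, and under (L.2) that
$n\beta\ge1$.

Under (L.1), $\hat I$ is a fixed function of $\zeta=h\xi$. It is smooth for
$\zeta\neq0$, with derivatives of order $j$ bounded by $C|\zeta|^{-j}$. Hence
$\hat I\hat P^{(k)}\in C^{d+3}$, which gives the bound on the second moment. Under
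(L.2) we use that $P^{(k)}$ annihilates polynomials of degree less than $2n$. With
$\varrho=\varrho(z)$ this gives
\[
\int|y|^2\dif|P^{(k)}B_{z,\varrho}|(y)\le C(h/\varrho)^{2n}(\varrho^2+|z|^2)\le Ch^2 ,
\]
and we integrate in $z$. Finally, $\hat N_\omega$ vanishes near $0$.

(iii) For $|\xi|_\infty\le2/h$ we have
\[
M(\hat I_\omega-\hat P_\omega)=-\psi^\sharp/\hat P+M(1/\hat P-\hat P_\omega).
\]
On this set $1/\hat P$ and $\hat P_\omega$ are smooth functions of $h\xi$, with
expansions $1\pm\frac n4|h\xi|^2+O(|h\xi|^4)$. So the right side equals
$-\psi^\sharp+\frac n2Mh^2|\xi|^2$, up to a term whose seminorm is at most
$C(h/r)^2w_r$ for $r\ge2h$. If $\lambda<2$, then
$[Mh^2|\xi|^2]_r\le C(h/r)^{2-\lambda}w_r$. If $\lambda=2$, then $|\xi|^2=\psi$ can
be replaced by $\psi^\sharp$. Using also \eqref{taylor}, we find a bounded
constant $a$ and $\gamma'>0$ such that
\[
m=e^{-ih\omega\cdot\xi}M(\hat I_\omega-\hat P_\omega)-a\psi^\sharp
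\quad\text{satisfies}\quad[m]_r\le C(h/r)^{\gamma'}w_r,\quad r\ge2h .
\]
This function is $\frac\pi h\Z^d$-periodic. By Lemma \ref{lem:mult} on the grid
$2h\Z^d$, $m/(1+\psi^\sharp)$ is the symbol of a measure of bounded norm.
\end{proof}

\section{Regularity in time}\label{sec:time}

Let $\alpha=1/\lambda$ if $\lambda>1$, and $\alpha=3/4$ if $\lambda\le1$.

\begin{lemma}\label{lem:time}
Assume {\rm(L.1)} or {\rm(L.2)}, and let $u=S^\Levy u_0$. For $0<t\le T$,
\[
\|u(t)-u_0\|\le Ct^\alpha,\qquad\|\Levy A(u(t))\|\le Ct^{\alpha-1}.
\]
\end{lemma}

\begin{proof}
By the equation and the $BV$ bound, it suffices to show that
$t\mapsto u(t)\in L^1$ has local Lipschitz constant at most $Ct^{\alpha-1}$.
Under (L.1) this is \cite[Corollary 3.6]{ACJ14}. That result bounds
$\|u(t)-u(s)\|$ by $C|t-s|$ plus a multiple of $|t^{1/\lambda}-s^{1/\lambda}|$ if
$1<\lambda\le2$, of $|t\ln t-s\ln s|$ if $\lambda=1$, and of $|t-s|$ if
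$\lambda<1$.

Assume (L.2). Moving a drift into $f$, we may assume that
$\Levy=\int(\delta_z-1-z\cdot\nabla)\dif\mu$. For $0<\eta<1$, the function
$u((1+\eta)t)$ solves \eqref{eq} with $(1+\eta)f$ and $(1+\eta)\Levy$. We couple
$\mu$ and $(1+\eta)\mu$ as follows. Fix $\ell\le1$. For $r<\ell$ we send
$r\vartheta$ to $r'\vartheta$, where
\[
\int_r^\ell g(s\vartheta)s^{-1-\lambda}\dif s=(1+\eta)\int_{r'}^\ell g(s\vartheta)s^{-1-\lambda}\dif s .
\]
Then $r\le r'$ and $c(r'-r)r'^{-1-\lambda}\le C\eta r'^{-\lambda}$, so
$r'-r\le C\eta r'$. On $\{|z|\ge\ell\}$ we couple $\mu$ with itself, and the excess
$\eta\mu$ with the origin. Lemma \ref{lem:W} gives
\[
\|u((1+\eta)t)-u(t)\|\le C\big(\epsilon+t\eta+t\eta^2\ell^{2-\lambda}/\epsilon+t\eta\ell^{1-\lambda}\big).
\]
With $\ell=t^{1/\lambda}\wedge1$ and $\epsilon=\eta\ell$, this is at most
$C\eta t^{1/\lambda}$.
\end{proof}

\section{Error estimates}\label{sec:error}

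The analysis rests on the following two results, which are proved in Section
\ref{sec:pf}.

\begin{proposition}[Comparison along a path]\label{prop:A}
Let $(L_\theta)_{0\le\theta\le1}$ be a $C^1$ path of jump operators with
$\del_\theta L_\theta=N_\theta(L_\theta-a)$, where $a\in\{0,1\}$. Assume that
\[
\hat N_\theta(0)=0,\qquad|N_\theta|\le\bar N,\qquad\int(h+|z|\wedge1)\dif\bar N\le Ch,
\]
and that $\|L_\theta A(u_0)\|\le\Lambda$ for all $\theta$. Then for $t\le T$,
\[
\|S_t^{L_1}u_0-S_t^{L_0}u_0\|\le C\sqrt{h\Lambda t}.
\]
\end{proposition}

\begin{proposition}[Comparison of two grids]\label{prop:N}
Let $\bar L_h$ and $L_h^\sharp$ be as in Lemma \ref{lem:two}, and assume that
$\|\bar L_hA(u_0)\|+\|L^\sharp_hA(u_0)\|\le\Lambda$. Then for $t\le T$,
\[
\|S_t^{\bar L_h}u_0-S_t^{L_h^\sharp}u_0\|\le C\sqrt{h\Lambda t}.
\]
\end{proposition}

\begin{theorem}[Optimal rate]\label{th:main}
Assume {\rm(A.1)--(A.3)}, and {\rm(L.1)} or {\rm(L.2)}. Let $u$ be the entropy
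solution of \eqref{eq}, and let $L_h$ be admissible with $h$ small. Let $U^n$ solve
\eqref{impl}, or \eqref{expl} under \eqref{cfl}. Then
\[
\max_{t_n\le T}\|u(t_n)-U^n\|_{L^1(\R^d)}\le C
\begin{cases}
h^{1/2}+\dt^{1/2},&0<\lambda<2,\\
h^{1/2}+\dt^{1/2}(1+|\ln\dt|),&\lambda=2 .
\end{cases}
\]
The logarithm can be omitted if $\Delta A(u_0)$ is a finite measure. In
particular, the error is at most $Ch^{1/2}$ for all $\lambda\in(0,2]$ when
$\dt\le ch^{1\vee\lambda}$.
\end{theorem}

\begin{proof}
1.\quad Assume first that $\|\Levy A(u_0)\|\le\Lambda$. By Lemma
\ref{lem:ratio}\,(a), $\|LA(u_0)\|\le C\Lambda$ for every operator $L$ in the chain
\[
L_h,\quad L^\sharp_{h/2},\quad\bar L_{h/2},\quad L^\sharp_{h/4},\quad\bar L_{h/4},\quad\dots
\]
Consecutive operators are either admissible on the same grid, or they form a pair
as in Lemma \ref{lem:two}. In the first case we use Lemma \ref{lem:ratio}\,(b) and
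Proposition \ref{prop:A}. In the second case we use Proposition \ref{prop:N}. At
mesh size $2^{-j}h$ the corresponding solutions differ by at most
$C\sqrt{2^{-j}h\Lambda t}$. So they form a Cauchy sequence in $C([0,T];L^1)$. The
symbols converge to $-\psi$, and by Lemma \ref{lem:lim} the limit is
$S^\Levy u_0$. Summing over $j$ and using \eqref{full}, we obtain
\begin{equation}\label{local}
\|\mathcal S^nu_0-S^\Levy_{t_n}u_0\|\le C\big(\sqrt{h\Lambda t_n}+\Lambda\sqrt{t_n\dt}\big).
\end{equation}
Since $\|U^n-\mathcal S^nu_0\|\le Ch$, this proves the theorem, without the
logarithm, when $\Levy A(u_0)$ is a finite measure.

2.\quad For general data let $s_j=2^j\dt$. By Lemma \ref{lem:time} we can apply
\eqref{local} with the initial value $u(s_j)$ and $\Lambda=Cs_j^{\alpha-1}$. For
$t_n\le s_j\le T$ this gives
\[
\|\mathcal S^nu(s_j)-u(s_j+t_n)\|\le C\big(h^{1/2}s_j^{\alpha/2}+\dt^{1/2}s_j^{\alpha-1/2}\big).
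\]
For the first time step, Lemmas \ref{lem:scheme}, \ref{lem:ratio}\,(a) and
\ref{lem:time} give
\[
\|\mathcal Su_0-u(\dt)\|\le\|u_0-u(\dt)\|+\|\mathcal Su(\dt)-u(\dt)\|\le C\dt^\alpha .
\]
As $\mathcal S$ is a contraction, the total error is at most $Ch$ plus the sum of
these errors over $s_j\le T$. The sums are geometric, except for the second one
when $\alpha=\frac12$. That sum has at most $C(1+|\ln\dt|)$ equal terms.
\end{proof}

\begin{remark}
The exponent $\frac12$ cannot be improved. If $A$ vanishes on the range of $u_0$,
then \eqref{eq} is a conservation law and the lower bounds of \cite{TT} apply.
\end{remark}

\begin{remark}
For $\lambda>1$ our weights are not those of \cite{CJ14}, and some change is
necessary. The method of \cite{CJ14} discards all jumps shorter than $h/2$. For a
symmetric fractional measure carried by such jumps it produces no diffusion,
although the variance of these jumps can be of order $h^{2-\lambda}$.
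\end{remark}

\section{Degenerate L\'evy measures}\label{sec:deg}

We now assume only (L.3). For $\tau>0$ the resolvent $G_\tau=(1-\tau\Levy)^{-1}$ is
a probability measure, and
\[
L^\tau=\Levy G_\tau=(G_\tau-1)/\tau
\]
is a jump operator. Let $G_\tau^h$ be obtained from $G_\tau$ by distributing each
point mass over the corners of its grid cell, with the multilinear interpolation
weights.

\begin{theorem}[Rates for general measures]\label{th:deg}
Assume {\rm(A.1)--(A.3)} and {\rm(L.3)}. Let $L_h=(G^h_\tau-1)/\tau$ with
$\tau=\ell^\lambda$. Let $U^n$ solve \eqref{impl}, or \eqref{expl} under
\eqref{cfl}, with $\dt\le h^\lambda$. Then
$\max_{t_n\le T}\|u(t_n)-U^n\|\le C\epsilon$ for $\ell=\epsilon^{1+\lambda}$ in each
of the following cases:
\begin{itemize}
\item[(a)] $\epsilon=h^{1/(1+\lambda)}$ and $\Levy A(u_0)$ is a finite measure, with
$\ell$ replaced by $\epsilon^2$;
\item[(b)] $\epsilon=h^{2/(2+\lambda+\lambda^2)}$, with no further assumption.
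\end{itemize}
\end{theorem}

\begin{proof}
1.\quad Let $\|\Levy A(u_0)\|\le\Lambda$ and $h\le\ell\le1$. Then
$\|L^\tau A(u_0)\|\le\Lambda$ for all $\tau$. Let $X$ be the L\'evy process
generated by $\Levy$. Splitting its jumps at size $t^{1/\lambda}$ gives
$\mathbb E(|X_t|\wedge1)\le Ct^{1/\lambda}$. Since $G_\tau$ is the law of $X$ at an
exponential time of mean $\tau$, we get $\int(|z|\wedge1)\dif G_\tau\le C\ell$, and
$G_s\le2G_\tau$ for $s\in[\tau/2,\tau]$. Moreover
\[
\del_sL^s=(L^s)^2=s^{-1}(G_s-1)L^s .
\]
So Proposition \ref{prop:A}, with $\ell$ in place of $h$, compares $L^\tau$ and
$L^{\tau/2}$. Summing over $\tau,\tau/2,\dots$ and using Lemma \ref{lem:lim}, we
find that $\|S_t^{L^\tau}u_0-S^\Levy_tu_0\|\le C\sqrt{\ell\Lambda}$.

The interpolation is a coupling which preserves means and moves points by at most
$\sqrt d\,h$. By Lemma \ref{lem:W},
$\|S_t^{L^\tau}u_0-S_t^{L_h}u_0\|\le Ch\tau^{-1/2}$. Also
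$\|L_hA(u_0)\|\le\Lambda+Ch/\tau$. Since $\dt\le h^\lambda\le\tau$, \eqref{full}
now gives
\begin{equation}\label{gen}
\|u(t_n)-U^n\|\le C\big(\sqrt{\ell\Lambda}+h\ell^{-\lambda/2}+h^{\lambda/2}\Lambda\big).
\end{equation}
With $\Lambda=O(1)$ and $\ell=h^{2/(1+\lambda)}$ this proves (a).

2.\quad For (b) we regularize $u_0$. Let $v_s-\epsilon^\lambda L^sA(v_s)=u_0$. As in
Lemma \ref{lem:scheme}, $v_s$ satisfies the same $L^1$, $L^\infty$ and $BV$ bounds
as $u_0$. By (L.3),
$\|\Levy(\rho_\epsilon*\phi)\|\le C\epsilon^{1-\lambda}(\|\phi\|+|\phi|_{BV})$.
Hence
\[
\|v_s-u_0\|\le C\epsilon+\epsilon^\lambda\|\Levy(\rho_\epsilon*A(v_s))\|\le C\epsilon .
\]
Along a sequence $s\to0$, $v_s$ converges in $L^1_{\rm loc}$ to a solution of
$v-\epsilon^\lambda\Levy A(v)=u_0$. Thus $\|v-u_0\|\le C\epsilon$ and
$\|\Levy A(v)\|\le C\epsilon^{1-\lambda}$. Apply \eqref{gen} to $v$ with
$\Lambda=C\epsilon^{1-\lambda}$ and $\ell=\epsilon^{1+\lambda}$. Since
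$h=\epsilon\,\ell^{\lambda/2}\le\epsilon^2$, all three terms are $O(\epsilon)$. We
return to $u_0$ by $L^1$-contraction.
\end{proof}

The next theorem concerns estimates that are uniform over a class of measures and
data, as are those of \cite{CJ14} and Theorem \ref{th:deg}.

\begin{theorem}[Lower bounds]\label{th:lower}
Let $d\ge2$, $\lambda\in(1,2)$, $m\in\{1,d\}$ and
$\frac{m+1}{2(m+\lambda)}<p<\frac12$. For every small $h$ there is a symmetric
measure $\mu$ with the following properties.

It satisfies {\rm(L.3)} with a constant independent of $h$, and
$\dif\mu\le|z|^{-d-\lambda}\dif z$ if $m=d$. For every jump operator $L_h$ on
$h\Z^d$ there are data $f,A,u_0$ such that
\[
\sup_{t\le1}\|S_t^{\Levy^\mu}u_0-S_t^{L_h}u_0\|>h^p .
\]
The Lipschitz constants of $f$ and $A$, the norms of $u_0$ in {\rm(A.3)}, and
$\|\Levy^\mu A(u_0)\|$ are bounded independently of $h$ and $L_h$.
\end{theorem}

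By \eqref{semi}, the error of the method is then at least $h^p/2$, even with exact
time integration. The case $m=1$ shows that the exponent in Theorem
\ref{th:deg}\,(a) is optimal. The case $m=d$ rules out the exponent $\frac12$ for
the class of fractional measures.

\begin{proof}
1.\quad\emph{The measure.} With a small $\iota>0$, put
\[
\varepsilon=h^p,\quad\ell=h^{\frac{m+1}{m+\lambda}},\quad\varsigma=h^\iota,\quad
\kappa=\varsigma\ell,\quad\theta=\varsigma h/\ell .
\]
Let $e$ be a unit vector at the angle $h/(2\ell)$ with $e_1$, and write
$z=z_\parallel e+z_\perp$. Then
\begin{equation}\label{grid}
|z_\perp|\ge c(h/\ell)|z|\qquad\text{for }z\in h\Z^d,\ |z|\le\ell .
\end{equation}
Let $\mu$ have the density $\theta^{m-d}|z|^{-d-\lambda}$ on
$\{\kappa/2<|z|<\kappa,\ |z_\perp|<\theta|z|\}$. It has the stated bounds. Put
$a=\frac12\int z_\parallel^2\dif\mu\asymp\theta^{m-1}\kappa^{2-\lambda}$. Then
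$a\theta^2\asymp\varsigma^{m+3-\lambda}\ell$. If $\iota$ is small, then as $h\to0$
\[
\varepsilon^2\ll a\theta^2,\qquad\varepsilon^2\ll\kappa\le\ell\ll\varepsilon,\qquad\kappa\ll a\ll1 .
\]
Let $L_h$ have jump measure $\mu_h$ and symbol $-\psi_h$. Suppose that the error is
at most $\varepsilon$ for all the data used below.

2.\quad\emph{Linear equations force long jumps.} Take $f=0$,
\[
A(u)=\frac u{1+\psi(\xi)},\qquad u_0=\frac{e^{-|x|^2}\cos(\xi\cdot x)}{1+|\xi|}.
\]
These data satisfy the required bounds. Evaluating Fourier transforms at $\xi$
gives
\[
\big|e^{-t\psi/(1+\psi)}-e^{-t\psi_h/(1+\psi)}\big|\le C\varepsilon(1+|\xi|),\qquad t\le1 .
\]
Taking logarithms,
\[
|\psi_h-\psi|\le C\varepsilon(1+|\xi|)(1+\psi)\le\tfrac12(1+\psi)\qquad\text{for }|\xi|\le c/\varepsilon .
\]
In this range $\psi\le Ca\theta^2|\xi|^2$ if $\xi\perp e$, and
$\psi\asymp a|\xi|^2$ if $\xi\parallel e$. We average
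$\re\psi_h=\int(1-\cos\xi\cdot z)\dif\mu_h$ over $\xi\perp e$, and evaluate it at
$\xi=ce/\varepsilon$. This gives
\[
\int(|z_\perp|\wedge\varepsilon)^2\dif\mu_h\le Ca\theta^2,\qquad
\int(|z_\parallel|\wedge\varepsilon)^2\dif\mu_h\ge ca .
\]
Also $|\psi_h|\le C(a+\varepsilon)$ for $|\xi|\le1$. Hence $\mu_h(|z|>1)\le C$.
Since $|\psi_h|^{1/2}$ is subadditive, we also get
\begin{equation}\label{cut}
|\psi_h(\xi)|\le C(a+\varepsilon)(1+|\xi|^2)\qquad\text{for all }\xi .
\end{equation}
Let $Z=\{\ell/2\le|z_\parallel|\le1,\ |z_\perp|\le|z_\parallel|\}$. By
\eqref{grid}, the complement of $Z$ contributes at most
$C(a\theta^2+\varepsilon^2+\varsigma^2a)\ll a$ to the second integral. Therefore
\begin{equation}\label{long}
\int_Z(|z_\parallel|\wedge\varepsilon)^2\dif\mu_h\ge ca .
\end{equation}

3.\quad\emph{A stationary staircase.} Let
$1/\eta=\lceil\varepsilon/(\varsigma^{1/4}\ell)\rceil$,
$s_j=j\varsigma^{1/2}\ell$, and
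\[
u_*(s)=\eta\sum_{j=1}^{1/\eta}\frac1{1+e^{-(s-s_j)/\kappa}},\qquad s=x_\parallel .
\]
Then $|u_*''|\le u_*'/\kappa$, and $u_*$ is within $C\varepsilon$ of
$H=\mathbf 1_{s>0}$ in $L^1(\R)$. Take $A(u)=\kappa u/a$. Then
$\Levy^\mu A(u_*)=\kappa K*u_*''$, where $K$ is a probability density on
$[-\kappa,\kappa]$. Define
\[
f(u_*(s))=\kappa(K*u_*')(s)\,e,\qquad f=0\text{ outside }(0,1).
\]
Then $|f'|\le3$, and $u_*$ is a stationary classical solution. The plateau values
$k_j=u_*(\frac12(s_j+s_{j+1}))$, $1\le j<1/\eta$, satisfy
\[
|k_j-j\eta|+|f(k_j)|\le Ce^{-c\varsigma^{-1/2}}.
\]

Let $u_0$ be $u_*$ times a fixed cutoff which equals $1$ on a large ball. These
data also satisfy the required bounds. For $u=S^{\Levy^\mu}u_0$ we test Kato's
inequality
\[
\del_t|u-u_*|+\Div q(u,u_*)\le\frac\kappa a\Levy^\mu|u-u_*|
\]
with a smooth cutoff that moves inwards at speed $3$. This gives
$\|u(t)-u_*\|_{L^1(B_7)}\le C\kappa$ for $t\le1$. So $v=S^{L_h}u_0$ satisfies
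$0\le v\le1$ and
\begin{equation}\label{sharp}
\|v(t)-H\|_{L^1(B_7)}\le C_1\varepsilon\qquad\text{for }t\le1 .
\end{equation}

4.\quad\emph{Long jumps dissipate too much.} We have
$\sgn(v-k)L_hv=L_h|v-k|-\int D\dif\mu_h(z)$, where $D\ge0$, and $D=2|v(x+z)-k|$ if
$k$ lies strictly between $v(x)$ and $v(x+z)$. Summing over the plateau values,
\[
\eta\sum_jD|_{k=k_j}\ge\tfrac14\big(|v(x+z)-v(x)|-4\eta\big)_+^2 .
\]
We sum the entropy inequalities in the same way, and test with a cutoff which
equals $1$ on $B_6$ and is supported in $B_7$. The summed entropy and entropy flux
are uniformly Lipschitz, and the flux is $O(\varepsilon)$ at $v=0$ and $v=1$. By
\eqref{sharp}, the time and flux terms are therefore $O(\varepsilon)$. By
\eqref{cut}, so is the term in which $L_h$ falls on the cutoff. Hence
\begin{equation}\label{diss}
\frac\kappa a\int_0^1\!\!\int\!\!\int_{B_6}\big(|v(x+z)-v(x)|-4\eta\big)_+^2\dif x\dif\mu_h(z)\dif t\le C\varepsilon .
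\end{equation}

Fix $z\in Z$, say with $b=z_\parallel>0$, and let $n=\lceil C_2\varepsilon/b\rceil$.
On $V_0=\{-nb<x_\parallel<0,\ |x_\perp|<1\}$ we have $H(x+nz)-H(x)=1$. If $C_2$ is
large, \eqref{sharp} gives $\int_{V_0}|v(x+nz)-v(x)|\dif x\ge cnb$. The set
$V=\bigcup_{0\le j<n}(V_0+jz)$ lies in $B_6$ and has measure at most $Cnb$. By
telescoping, $\int_V|v(x+z)-v(x)|\dif x\ge cb$. Since $b\ge\ell/2$, we have
$\eta n\to0$. The Cauchy--Schwarz inequality now gives
\[
\int_V\big(|v(x+z)-v(x)|-4\eta\big)_+^2\dif x\ge cb/n\ge c(b\wedge\varepsilon)^2/\varepsilon .
\]
With \eqref{long} and \eqref{diss} this yields $\kappa\le C\varepsilon^2$, a
contradiction.
\end{proof}

\begin{remark}
Under (L.3) several questions remain open. We do not know whether the exponent in
Theorem \ref{th:deg}\,(a) holds for all $BV$ data. For fractional measures, $d\ge2$
and data as in (a), we only know that the best uniform exponent lies between
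$\frac1{1+\lambda}$ and $\frac{d+1}{2(d+\lambda)}$. Theorem \ref{th:lower} says
nothing about $d=1$.
\end{remark}

\section{The proofs of Propositions \ref{prop:A} and \ref{prop:N}}\label{sec:pf}

We denote the final time by $\bar t$. In both proofs we may assume that
$h\le\Lambda\bar t\le1/h$. Otherwise the claims follow from \eqref{lip} or from the
$L^1$ bound.

\begin{proof}[Proof of Proposition \ref{prop:A}]\

1.\quad\emph{An artificial viscosity.} We may assume that $\bar N$ is symmetric.
Let $\bar N_1$ be its restriction to $\{|z|\le1\}$. For a measure $\Gamma$, let
$\Gamma^\flat$ be the average over $s\in[0,1]$ of its images under $y\mapsto sy$.
If $c$ is small, the equation
\begin{equation}\label{Gam}
\Gamma=\bar N_1+\sum_l(\delta_{he_l}+\delta_{-he_l})+c(1+\bar N_1)\Gamma^\flat
\end{equation}
is solved by a Neumann series in the norm $\int(1+|y|/h)\dif|\Gamma|$. The solution
is non-negative and symmetric, and $\int(h+|y|)\dif\Gamma\le Ch$. Put
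\[
\dif J=\frac{\Lambda\dif\Gamma}{h+|y|},\qquad\mathcal V=J-\|J\| .
\]
With $L_f={\rm Lip}(f)$, let $\mathcal F$ be the Lax--Friedrichs operator
\[
\mathcal Fu=\frac1{2h}\sum_l\Big[(\delta_{he_l}-1)(L_fu-f_l(u))+(\delta_{-he_l}-1)(L_fu+f_l(u))\Big].
\]
Then
\begin{equation}\label{point}
\int|y|^2\dif J\le Ch\Lambda,\qquad|\mathcal Fu|+|\mathcal Vu|\le C\Lambda\,\Gamma^\flat|\nabla u| .
\end{equation}

Let $u=u^\theta$ solve the ordinary differential equation
\begin{equation}\label{ode}
\del_tu=\mathcal Fu+\mathcal Vu+L_\theta A(u),\qquad u(0)=u_0,
\end{equation}
in $L^1\cap L^\infty$. As in Lemma \ref{lem:scheme}, the flow is a translation
invariant contraction. Hence $|u|_{BV}\le C$, $\|\del_tu\|\le C\Lambda$ and
$\|L_\theta A(u)\|\le C\Lambda$. By \eqref{visc} and \eqref{point} we are in the
standard case of Lemma \ref{lem:K}, so
$\|u^\theta(\bar t)-S^{L_\theta}_{\bar t}u_0\|\le C\sqrt{h\Lambda\bar t}$.

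It remains to bound $\|u^1(\bar t)-u^0(\bar t)\|$. The operators in \eqref{ode} are
bounded, so $u^\theta$ and $L_\theta A(u_0)$ depend continuously on the data. We
may therefore assume that $f$, $A$ and $u_0$ are mollified. Then $u$ is $C^1$ in
$(x,t,\theta)$, and we will bound $\|\del_\theta u(\bar t)\|$.

2.\quad\emph{The adjoint equation.} Let $\mathcal B(t)$ be the linearization of the
right side of \eqref{ode} at $u$. It is $\mathcal V$ plus a sum of terms
$\zeta\mapsto L(b\zeta)$, where $L$ is a jump operator and $b\ge0$ is bounded. So
the evolution $\del_t\zeta=\mathcal B\zeta$ preserves positivity and mass. Both
$\del_tu$ and $\del_{x_l}u$ solve it. Let $W$ be its solution with
$W(0)=|\del_tu(0)|+\Lambda\sum_l|\del_{x_l}u_0|$. Then
\begin{equation}\label{W}
|\del_tu|+\Lambda|\nabla u|\le W,\qquad\|W(t)\|\le C\Lambda .
\end{equation}

Let $\del_t\varphi+\mathcal B^*\varphi=0$ and
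$\varphi(\bar t)=\sgn\del_\theta u(\bar t)$, so that $|\varphi|\le1$. Write
$d_y\varphi=\varphi(\cdot+y)-\varphi$. The operator $\mathcal B^*\varphi$ is the
integral of $d_y\varphi$ against a kernel that dominates $J$. Hence
$\del_t\varphi^2+\mathcal B^*\varphi^2\ge\int|d_y\varphi|^2\dif J(y)$. Multiplying
by $W$ and integrating,
\[
\int_0^{\bar t}\!\!\iint W|d_y\varphi|^2\dif J(y)\dif x\dif t\le\|W(\bar t)\|\le C\Lambda .
\]
By the Cauchy--Schwarz inequality and the definition of $J$,
\begin{equation}\label{CS}
\int_0^{\bar t}\!\!\iint W|d_y\varphi|\dif\Gamma(y)\dif x\dif t
\le C\Big(\Lambda\bar t\int(h+|y|)\dif\Gamma\Big)^{1/2}\le C\sqrt{h\Lambda\bar t}.
\end{equation}

3.\quad\emph{The source term.} The function $\del_\theta u$ solves the linearized
equation with source $N_\theta(L_\theta-a)A(u)$ and initial value $0$. Since
$\hat N_\theta(0)=0$, duality gives
\[
\|\del_\theta u(\bar t)\|=\int_0^{\bar t}\!\!\iint L_\theta A(u)\,d_{-z}\varphi\dif N_\theta(z)\dif x\dif t
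-a\int_0^{\bar t}\!\!\int\varphi\,N_\theta A(u)\dif x\dif t .
\]
We have $\|N_\theta A(u)\|\le Ch$ and $\bar N(|z|>1)\le Ch$. So the last term and the
part $|z|>1$ of the first term are at most
$Ch\Lambda\bar t\le C\sqrt{h\Lambda\bar t}$.

For $|z|\le1$ we use the equation. By \eqref{ode}, \eqref{point} and \eqref{W},
\[
|L_\theta A(u)|\le W+C\,\Gamma^\flat W .
\]
In the term with $\Gamma^\flat W$ we change variables and use
\[
|\varphi(x-y-z)-\varphi(x-y)|\le|d_{-y-z}\varphi(x)|+|d_{-y}\varphi(x)| .
\]
The remaining part is then bounded by a multiple of the left side of \eqref{CS},
with $\Gamma$ replaced by $\bar N_1+\bar N_1\Gamma^\flat+\Gamma^\flat$. By
\eqref{Gam} this measure is at most $C\Gamma$. Hence
$\|\del_\theta u(\bar t)\|\le C\sqrt{h\Lambda\bar t}$, and we integrate in $\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:N}]
We construct an auxiliary function $u$ and compare it with both
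$S^{\bar L_h}u_0$ and $v=S^{L_h^\sharp}u_0$. Let $\tau=h/\Lambda$.

1.\quad\emph{The auxiliary scheme.} Let $\bar N$ be the sum of the measures
$|N_\omega|$ and their reflections. By Lemma \ref{lem:two}\,(ii),
$\|\bar N\|\le\frac1{16}$. Let $Y=\supp P+\supp P$, which is a finite set. Put
$b_0=1+8|Y|$ and
\[
\Gamma=(1-8\|\bar N\|)\sum_{j\ge0}(8\bar N)^j,\qquad
J_0=b_0\delta_0+8\sum_{y\in Y}\delta_y,\qquad J=\Gamma J_0 .
\]
Then $\Gamma$ is a symmetric probability measure with second moment at most
$Ch^2$, and
\begin{equation}\label{dom}
8\bar N\Gamma\le\Gamma,\qquad\Gamma\ge\tfrac12(1+8\bar N),\qquad1+\|J\|=2b_0 .
\end{equation}
Let $S^0_t$ be the entropy semigroup of the conservation law $\del_tu+\Div f(u)=0$.
We define $u^0=u_0$ and
\begin{equation}\label{aux}
u^n=\Gamma S^0_\tau u^{n-1}+(J-\|J\|)u^n+\tau\bar L_hA(u^n).
\end{equation}
As for \eqref{impl}, the map $u^{n-1}\mapsto u^n$ is a well defined, monotone and
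translation invariant $L^1$-contraction. Hence $|u^n|_{BV}\le C$, and
\[
\|u^n-u^{n-1}\|\le\|u^1-u^0\|\le\|\Gamma S_\tau^0u_0-u_0\|+\|(J-\|J\|)u_0\|+\tau\Lambda\le Ch .
\]
We set $u(t)=u^n$ for $(n-1)\tau<t\le n\tau$, and $u(t)=u_0$ for $t\le0$. Then
$\|u(t)-u(s)\|\le C(\Lambda|t-s|+h)$.

2.\quad\emph{Rewriting the scheme.} Apply $1+N_\omega$ to \eqref{aux}. By
\eqref{key},
\begin{equation}\label{aux2}
u^n=\Gamma_\omega S^0_\tau u^{n-1}+(J_\omega-\|J\|)u^n+\tau g_\omega,
\end{equation}
where
\[
g_\omega=M(I_\omega P-1)A(u^n),\qquad\Gamma_\omega=(1+N_\omega)\Gamma,\qquad
J_\omega=\Gamma_\omega J_0-2b_0N_\omega .
\]
The point is that \eqref{aux2} is still monotone. Indeed, by \eqref{dom},
$\Gamma_\omega\ge\frac12\Gamma$ and
\[
J_\omega\ge\tfrac14(1+8\bar N)J_0-2b_0\bar N\ge\tfrac14J_0\ge2\sum_{y\in Y}\delta_y .
\]
By Lemma \ref{lem:two}\,(ii), $\Gamma_\omega$ and $J_\omega$ have masses $1$ and
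$\|J\|$, first moment zero, and second moments at most $Ch^2$.

3.\quad\emph{Entropy inequalities.} Put
\[
D_y(x,k)=|u^n(x+y)-k|-\sgn(u^n(x)-k)\,(u^n(x+y)-k)\ge0 .
\]
Subtract $k$ from \eqref{aux2} and multiply by $\sgn(u^n-k)$. This gives
\[
|u^n-k|\le\Gamma_\omega|S^0_\tau u^{n-1}-k|+(J_\omega-\|J\|)|u^n-k|+\tau R_\omega,
\]
where
\[
R_\omega=\sgn(u^n-k)g_\omega-\frac2\tau\sum_{y\in Y}D_y .
\]
The entropy inequality for $S^0$ gives
\[
|S^0_\tau u^{n-1}-k|\le|u^{n-1}-k|-\Div\int_0^\tau q(S^0_su^{n-1},k)\dif s .
\]
Divide by $\tau$. By \eqref{visc}, the terms with $\Gamma_\omega-1$ and
$J_\omega-\|J\|$ are divergences of size $Ch^2/\tau=Ch\Lambda$. Replacing
$S^0_su^{n-1}$ by $u^n$ in the flux gives a divergence of size $Ch$. The difference
quotient in time equals $\del_t$ of the mean of $|u-k|$ over $(t-\tau,t)$, and this
mean differs from $|u-k|$ by at most $|u^n-u^{n-1}|$. Therefore
\[
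\del_t|u-k|+\Div q(u,k)\preceq R_\omega\qquad\text{for all }\omega\in\Omega .
\]

The same computation for \eqref{aux} gives this inequality with the right side
$\sgn(u-k)\bar L_hA(u)$. By the standard case of Lemma \ref{lem:K},
$\|u(\bar t)-S^{\bar L_h}_{\bar t}u_0\|\le C\sqrt{h\Lambda\bar t}$. It remains to
compare $u$ with $v$. We use Lemma \ref{lem:K} with
$R=\sgn(v-k)L_h^\sharp A(v)$.

4.\quad\emph{The functions $\tilde u$ and $\tilde v_\omega$.} Let $\tilde u(x)$ be the
smallest solution of
\[
A(\tilde u)=PA(u)
\]
that lies between the minimum and the maximum of $u$ on $x+\supp P$. Since
$\supp P$ has a bounded number of points, $\|\tilde u-u\|\le Ch$.

Let $v_-(x)$ and $v_+(x)$ be the minimum and the maximum of $v$ on $x+\supp P$. Let
$\tilde v_\omega(x)$ be the smallest solution of
\begin{equation}\label{pen}
M\big(I_\omega A(v)-A(\tilde v_\omega)\big)=r_\omega
:=\frac{(\tilde v_\omega-v_+)_+-(v_--\tilde v_\omega)_+}\tau .
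\end{equation}
It exists because $MA(\tilde v_\omega)+r_\omega$ is a continuous non-decreasing
function of $\tilde v_\omega$ which maps $\R$ onto $\R$. If $r_\omega>0$, then
$A(\tilde v_\omega)\ge A(v_+)\ge P_\omega A(v)$, and the reverse inequality between
$A(\tilde v_\omega)$ and $P_\omega A(v)$ holds if $r_\omega<0$. Hence
$|r_\omega|\le M|(I_\omega-P_\omega)A(v)|$. By Lemma \ref{lem:two}\,(iii) and
\eqref{lip}, $\|r_\omega\|\le C\Lambda$. Consequently
\[
\|\tilde v_\omega-v\|\le\|v_+-v_-\|+\tau\|r_\omega\|\le Ch .
\]

5.\quad\emph{Verification of \eqref{kato}.} Fix $b,t,s$, and write $u$ for
$u(\cdot+b,t)$ and $v$ for $v(\cdot,s)$. Put
\begin{align*}
X_\omega&=A(u)-A(\tilde v_\omega),&s_\omega&=\sgn(u-\tilde v_\omega),\\
X&=PA(u)-A(v),&\tilde s&=\sgn(\tilde u-v).
\end{align*}
Then $s_\omega X_\omega=|X_\omega|$ and $\tilde sX=|X|$. From \eqref{pen} and
$P=2^{-d}\sum_\omega P_\omega$ we get
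\begin{align*}
g_\omega&=M(I_\omega X-X_\omega)+r_\omega,\\
L_h^\sharp A(v)&=M\Big(X-2^{-d}\sum_\omega P_\omega X_\omega\Big)+2^{-d}\sum_\omega P_\omega r_\omega .
\end{align*}
Multiply by $s_\omega$ and by $-\tilde s$, and integrate. Since $I_\omega$ and
$P_\omega$ are probability measures and $P_\omega$ is symmetric,
\begin{align*}
\int s_\omega g_\omega&\le M\|X\|-M\|X_\omega\|+\int r_\omega s_\omega,\\
-\int\tilde s\,L^\sharp_hA(v)&\le-M\|X\|+2^{-d}\sum_\omega\Big(M\|X_\omega\|-\int r_\omega P_\omega\tilde s\Big).
\end{align*}
When we average over $\omega$ and add, all terms with $M$ cancel. So the left side
of \eqref{kato} is at most
\[
2^{-d}\sum_\omega\int\Big[r_\omega(s_\omega-P_\omega\tilde s)
-\frac2\tau\sum_{y\in Y}D_y\big(x,\tilde v_\omega(x)\big)\Big]\dif x .
\]
It is enough to show that, for every $x$ and every $z\in\supp P$,
\begin{equation}\label{last}
r_\omega(x)\big(s_\omega(x)-\tilde s(x+z)\big)\le\frac2\tau\sum_{y\in Y}D_y(x,k),\qquad k=\tilde v_\omega(x).
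\end{equation}
By symmetry we may assume that $r=r_\omega(x)>0$. There is nothing to prove unless
$s_\omega(x)>\tilde s(x+z)$. In that case $s_\omega(x)\ge0$, and
\[
\tilde u(x+z)\le v(x+z)\le v_+(x)=k-\tau r .
\]
By the choice of $\tilde u$ there is a $y\in Y$ with
$u(x+y)\le\tilde u(x+z)\le k-\tau r$. For this $y$,
\[
D_y(x,k)=(1+s_\omega(x))\,(k-u(x+y))\ge\tau r .
\]
The left side of \eqref{last} is at most $2r$, so \eqref{last} holds.

Lemma \ref{lem:K} now gives $\|u(\bar t)-v(\bar t)\|\le C\sqrt{h\Lambda\bar t}$.
Together with step 3, this proves the proposition.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACJ12} N.~Alibaud, S.~Cifani, and E.~R.~Jakobsen.
Continuous dependence estimates for nonlinear fractional convection-diffusion equations.
\emph{SIAM J. Math. Anal.} 44 (2012), 603--632.

\bibitem{ACJ14} N.~Alibaud, S.~Cifani, and E.~R.~Jakobsen.
Optimal continuous dependence estimates for fractional degenerate parabolic equations.
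\emph{Arch. Ration. Mech. Anal.} 213 (2014), 705--762; arXiv:1307.1218.

\bibitem{AR} S.~Asmussen and J.~Rosi\'nski.
Approximations of small jumps of L\'evy processes with a view towards simulation.
\emph{J. Appl. Probab.} 38 (2001), 482--493.

\bibitem{BP} F.~Bouchut and B.~Perthame.
Kru\v{z}kov's estimates for scalar conservation laws revisited.
\emph{Trans. Amer. Math. Soc.} 350 (1998), 2847--2870.

\bibitem{CGT} F.~Cagnetti, D.~Gomes, and H.~V.~Tran.
Convergence of a semi-discretization scheme for the Hamilton--Jacobi equation: a new approach with the adjoint method.
\emph{Appl. Numer. Math.} 73 (2013), 2--15.

\bibitem{Car} J.~Carrillo.
Entropy solutions for nonlinear degenerate problems.
\emph{Arch. Ration. Mech. Anal.} 147 (1999), 269--361.

\bibitem{ChJ} I.~Chowdhury and E.~R.~Jakobsen.
Precise error bounds for numerical approximations of fractional HJB equations.
arXiv:2308.16434.

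\bibitem{CRSTV} \'O.~Ciaurri, L.~Roncal, P.~R.~Stinga, J.~L.~Torrea, and J.~L.~Varona.
Nonlocal discrete diffusion equations and the fractional discrete Laplacian, regularity and applications.
\emph{Adv. Math.} 330 (2018), 688--738.

\bibitem{CJ11} S.~Cifani and E.~R.~Jakobsen.
Entropy solution theory for fractional degenerate convection-diffusion equations.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 28 (2011), 413--441.

\bibitem{CJ14} S.~Cifani and E.~R.~Jakobsen.
On numerical methods and error estimates for degenerate fractional convection-diffusion equations.
\emph{Numer. Math.} 127 (2014), 447--483; arXiv:1201.6079.

\bibitem{CG} B.~Cockburn and G.~Gripenberg.
Continuous dependence on the nonlinearities of solutions of degenerate parabolic equations.
\emph{J. Differential Equations} 151 (1999), 231--251.

\bibitem{CL} M.~G.~Crandall and T.~M.~Liggett.
Generation of semi-groups of nonlinear transformations on general Banach spaces.
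\emph{Amer. J. Math.} 93 (1971), 265--298.

\bibitem{DEJ} F.~del Teso, J.~Endal, and E.~R.~Jakobsen.
Robust numerical methods for nonlocal (and local) equations of porous medium type. Part II: Schemes and experiments.
\emph{SIAM J. Numer. Anal.} 56 (2018), 3611--3647.

\bibitem{Ev} L.~C.~Evans.
Adjoint and compensated compactness methods for Hamilton--Jacobi PDE.
\emph{Arch. Ration. Mech. Anal.} 197 (2010), 1053--1088.

\bibitem{GMS} N.~Guillen, C.~Mou, and A.~\'Swi\c{e}ch.
Coupling L\'evy measures and comparison principles for viscosity solutions.
\emph{Trans. Amer. Math. Soc.} 372 (2019), 7327--7370.

\bibitem{KKR} K.~H.~Karlsen, U.~Koley, and N.~H.~Risebro.
An error estimate for the finite difference approximation to degenerate convection-diffusion equations.
\emph{Numer. Math.} 121 (2012), 367--395.

\bibitem{KR} K.~H.~Karlsen and N.~H.~Risebro.
On the uniqueness and stability of entropy solutions of nonlinear degenerate parabolic equations with rough coefficients.
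\emph{Discrete Contin. Dyn. Syst.} 9 (2003), 1081--1104.

\bibitem{KRS14} K.~H.~Karlsen, N.~H.~Risebro, and E.~B.~Storr{\o}sten.
$L^1$ error estimates for difference approximations of degenerate convection-diffusion equations.
\emph{Math. Comp.} 83 (2014), 2717--2762.

\bibitem{KRS16} K.~H.~Karlsen, N.~H.~Risebro, and E.~B.~Storr{\o}sten.
On the convergence rate of finite difference methods for degenerate convection-diffusion equations in several space dimensions.
\emph{ESAIM Math. Model. Numer. Anal.} 50 (2016), 499--539.

\bibitem{Kuz} N.~N.~Kuznetsov.
Accuracy of some approximate methods for computing the weak solutions of a first-order quasi-linear equation.
\emph{USSR Comput. Math. Math. Phys.} 16 (1976), 105--119.

\bibitem{MO} I.~Miyadera and S.~\^Oharu.
Approximation of semi-groups of nonlinear operators.
\emph{T\^ohoku Math. J.} 22 (1970), 24--47.

\bibitem{MW} T.~S.~Motzkin and W.~Wasow.
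On the approximation of linear elliptic differential equations by difference equations with positive coefficients.
\emph{J. Math. Physics} 31 (1953), 253--259.

\bibitem{Sato} K.~Sato.
\emph{L\'evy processes and infinitely divisible distributions.}
Cambridge University Press, 1999.

\bibitem{TT} T.~Tang and Z.-H.~Teng.
The sharpness of Kuznetsov's $O(\sqrt{\Delta x})$ $L^1$-error estimate for monotone difference schemes.
\emph{Math. Comp.} 64 (1995), 581--589.

\end{thebibliography}

\end{document}
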